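\documentclass[10pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\GG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\arcosh}{arcosh}

\title{On the Baik--Rains conjecture for the longest rows\\ under the $\beta$-Plancherel measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract:}
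The $\beta$-Plancherel measure gives a partition $\lambda$ of $n$ a probability proportional to $(f^\lambda)^\beta$, where $f^\lambda$ counts the standard Young tableaux of shape $\lambda$. Baik and Rains conjectured that its longest rows fluctuate like the largest particles of the Gaussian $\beta$-ensemble. This was known for $\beta=2$ and $\beta=1$, which correspond to longest increasing subsequences of permutations and of involutions. We prove the conjecture for every $\beta>0$, together with a local limit theorem for the first row. The proof uses a discrete maximum principle, a monotone comparison with the Gaussian ensemble, and a removal of Poissonization with vanishing relative error.

\section{Introduction}\label{sec:intro}

We write $\lambda\vdash n$, or $|\lambda|=n$, when $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ is a partition of $n$. Its conjugate is $\lambda'$, and $f^\lambda$ is the number of standard Young tableaux of shape $\lambda$. For $\beta>0$, the $\beta$-Plancherel measure is
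\begin{equation}\label{eq:measure}
 \PP_n(\lambda):=\frac{(f^\lambda)^\beta}{\sum_{\mu\vdash n}(f^\mu)^\beta},
 \qquad\lambda\vdash n.
\end{equation}
For example, $\PP_4\{\lambda_1=2\}=(2^\beta+3^\beta)/(2+2^\beta+2\cdot3^\beta)$. By Schensted's theorem~\cite{Schensted}, $\lambda_1$ has the law of the length of a longest increasing subsequence of a uniform permutation when $\beta=2$, and of a uniform involution when $\beta=1$.

The Gaussian $\beta$-ensemble of size $M$ is the random vector $y_1>\cdots>y_M$ with density proportional to
\begin{equation}\label{eq:gauss}
 \prod_{i<j}(y_i-y_j)^\beta\prod_i e^{-\beta y_i^2/4}.
\end{equation}
Ram\'irez, Rider and Vir\'ag~\cite[Theorem~1.1]{RRV} proved that for each fixed $r$,
\begin{equation}\label{eq:rrv}
 \bigl(M^{1/6}(y_i-2\sqrt M)\bigr)_{i\le r}\Longrightarrow(\xi_1,\ldots,\xi_r)
 \qquad(M\to\infty),
\end{equation}
where $-\xi_1<-\xi_2<\cdots$ are the eigenvalues of the stochastic Airy operator. The law of $\xi_1$ is the Tracy--Widom $\beta$ distribution. It is log-concave~\cite{BKM} and has full support~\cite{RRV}, so it has a bounded continuous density $f_\beta$.

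Baik and Rains~\cite{BR1,BR2} considered the measures~\eqref{eq:measure} in their work on involutions. They conjectured that, for every $\beta$, the rows behave for large $n$ like the particles of~\eqref{eq:gauss}. In terms of the limit~\eqref{eq:rrv}, which was constructed later, their conjecture reads as follows.

\begin{conjecture}[Baik--Rains]\label{conj:BR}
Let $\beta>0$ and $r\ge1$. Under $\PP_n$, as $n\to\infty$,
\[
 \left(\frac{\lambda_i-2\sqrt n}{n^{1/6}}\right)_{i\le r}\Longrightarrow(\xi_1,\ldots,\xi_r).
\]
\end{conjecture}

The limit shape of Logan and Shepp~\cite{LS} and Vershik and Kerov~\cite{VK} is the same for all $\beta$, but it says nothing on the scale $n^{1/6}$. For $\beta=2$, the first row was treated by Baik, Deift and Johansson~\cite{BDJ}, and the joint law by Okounkov~\cite{Okounkov}, Borodin, Okounkov and Olshanski~\cite{BOO}, and Johansson~\cite{Johansson}. For $\beta=1$, the first row was treated by Baik and Rains~\cite{BR1}; see~\cite{FNR} for correlation functions. These results depend on exact formulas special to the two values. As far as we know, the conjecture has been open for every other $\beta$, even for $r=1$.

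The closest result for general $\beta$ concerns a different measure. Borodin, Gorin and Guionnet~\cite{BGG} replaced the interaction $(x_i-x_j)^\beta$ by a ratio of gamma functions on a shifted lattice, for which exact loop equations hold. Using these equations, Guionnet and Huang~\cite{GH} proved edge universality for such ensembles, and for the Jack deformation of the Plancherel measure, when $\beta\ge1$. The measure~\eqref{eq:measure} has the undeformed interaction on $\ZZ$, to which those equations do not apply.

There is a second obstacle. The usual way to remove Poissonization needs the distribution functions to be monotone in $n$, and we know of no such property for general $\beta$. The same step is the difficulty in Chen's conjecture~\cite{Chen} that $\PP_n\{\lambda_1=k\}$ is log-concave in $k$ for $\beta=2$. Baslingker, Krishnapur and Madiman~\cite{BKM} proved its Poissonized form. Xia~\cite{Xia} reached fixed size, for large $n$, by comparing each individual mass with a Poissonized model and controlling the relative error. Li~\cite{Li} then proved Chen's conjecture for all $n$ by a Markov chain argument.

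Like Xia, we reach fixed size without monotonicity in $n$, here in a setting with no determinantal formula, and obtain two results.

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj:BR} holds for every $\beta>0$ and every $r\ge1$.
\end{theorem}

\begin{theorem}\label{thm:local}
For every $\beta>0$,
\[
 \lim_{n\to\infty}\ \sup_{k\in\ZZ}\left|\,n^{1/6}\,\PP_n\{\lambda_1=k\}
 -f_\beta\!\left(\frac{k-2\sqrt n}{n^{1/6}}\right)\right|=0.
\]
\end{theorem}

The proof resembles that of~\cite{Xia} in outline: we estimate the Poissonized model at a real parameter by a discrete maximum principle, split off the top of the diagram by an exact identity, and return to fixed size with a bound on the relative error. The tools differ. Xia's maximum principle concerns the discrete Painlev\'e II equation, and ours concerns a discrete Hilbert transform. Xia extracts coefficients by a contour integral, and we use an injection that stores the excess size in the first columns.

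Several ideas come from earlier work. Our stability condition is an approximate form of the variational conditions for a constrained equilibrium measure~\cite{DS}, and passing from potentials to counting functions goes back to Erd\H os and Tur\'an~\cite{ET}. Conditioning on all but the top particles follows Bourgade, Erd\H os and Yau~\cite{BEY}. Monotone comparison is used for edge universality by Aggarwal and Huang~\cite{AH}. The log-concavity argument in the proof of Theorem~\ref{thm:local} is that of~\cite{BKM}.

Section~\ref{sec:prelim} fixes notation, states the published results that we use, and proves a deterministic rigidity lemma. Section~\ref{sec:proof} proves both theorems in four steps. Section~\ref{sec:remarks} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\beta>0$ is fixed and $z$ is a large real parameter. The constants $c,C>0$ and all implied constants depend only on $\beta$, and on the test function when there is one.

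Put $\ZZ':=\ZZ+\frac12$. To a partition $\lambda$ we attach
\[
 x_i:=\lambda_i-i+\tfrac12,\qquad X:=\{x_1>x_2>\cdots\}\subset\ZZ'.
\]
The points of $X$ are \emph{particles}, and the other points of $\ZZ'$ are \emph{holes}. The particles of $\lambda'$ are the negatives of the holes of $\lambda$. Define the weight and the Poissonized measure by
\[
 W(\lambda):=\frac{z^{|\lambda|}f^\lambda}{|\lambda|!},\qquad
 \QQ_z(\lambda):=\frac{W(\lambda)^\beta}{\sum_\mu W(\mu)^\beta},
\]
where $\mu$ runs over all partitions. Then $W(\lambda')=W(\lambda)$, and $\PP_n$ is $\QQ_z$ conditioned on $|\lambda|=n$. Since $f^\lambda\le\sqrt{|\lambda|!}$, the partitions of $m$ contribute at most $2^m(ez^2/m)^{\beta m/2}$ to the denominator, while the empty partition contributes $1$. Hence $\QQ_z$ is well defined, and
\begin{equation}\label{eq:sizetail}
 \QQ_z\{|\lambda|>z^3\}\to0\qquad(z\to\infty).
\end{equation}
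If $\Psi$ is an injective map from a set of partitions to partitions, then for every $\ell$,
\begin{equation}\label{eq:inject}
 \QQ_z\{\lambda:W(\Psi\lambda)>e^{\ell}W(\lambda)\}\le e^{-\beta\ell}.
\end{equation}

For $R\ge\lambda_1'$, the Frobenius form of the hook-length formula is
\begin{equation}\label{eq:frob}
 W(\lambda)=z^{|\lambda|}\,\frac{\prod_{i<j\le R}(x_i-x_j)}{\prod_{i\le R}\Gamma(x_i+R+\frac12)}.
\end{equation}
For an integer $I\ge0$ and any $R\ge\max(I,\lambda'_1)$, set
\[
 P_I(w):=\frac{z^w}{\Gamma(w+R+\frac12)}\prod_{I<j\le R}(w-x_j).
\]
This entire function does not depend on $R$, and it depends on $\lambda$ only through the rows below row $I$. By~\eqref{eq:frob},
\begin{equation}\label{eq:factor}
 W(\lambda)=c_I(\lambda_{I+1},\lambda_{I+2},\ldots)\prod_{i<j\le I}(x_i-x_j)\prod_{i\le I}P_I(x_i)
\end{equation}
for a positive function $c_I$. For $w>x_{I+1}$ we have $P_I(w)>0$ and
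\begin{equation}\label{eq:Pder}
 (\log P_I)'(w)=\lim_{R\to\infty}\Bigl(\sum_{I<j\le R}\frac1{w-x_j}-\log\frac Rz\Bigr),\qquad
 (\log P_I)''(w)=-\sum_{j>I}\frac1{(w-x_j)^2}.
\end{equation}

A \emph{move} replaces a particle $a$ by a hole $b$, where $|a|,|b|\le z^3$. It produces a partition $\lambda^{a\to b}$ of size $|\lambda|+b-a$. Put $v(x):=\log|P_0(x)|$ if $x$ is a hole, and $v(x):=\log|P_0'(x)|$ if $x$ is a particle. Then~\eqref{eq:frob} gives
\begin{equation}\label{eq:move}
 \log\frac{W(\lambda^{a\to b})}{W(\lambda)}=v(b)-v(a)-\log|b-a|.
\end{equation}
We call $\lambda$ \emph{$\ell$-stable} if $|\lambda|\le z^3$ and no move multiplies $W$ by more than $e^\ell$. This property is invariant under conjugation.

Besides~\eqref{eq:rrv}, we use four published results.

\begin{enumerate}
\item[(A)] \emph{Rigidity of the Gaussian ensemble} (\cite[Theorem~2.4]{BEY}; see also~\cite{BMP}). In~\eqref{eq:gauss}, put $s_j:=M^{1/6}(y_j-2\sqrt M)$. Let
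\[
 \varrho_M(u):=\frac{\sqrt u}{\pi}\Bigl(1-\frac{u}{4M^{2/3}}\Bigr)_+^{1/2}\qquad(u\ge0),
\]
and let $u_j$ be the least solution of $\int_0^{u_j}\varrho_M=j$. For every $\beta>0$ and $\varepsilon>0$, with probability tending to one, $|s_j+u_j|\le M^\varepsilon\min(j,M+1-j)^{-1/3}$ for all $j\le M$.

\item[(B)] \emph{The Holley--Preston inequality} (\cite{Preston}, \cite[Theorem~2.2]{KR}). Let $g_1,g_2$ be probability densities on $\RR^K$ with $g_1(a)g_2(b)\le g_1(a\wedge b)g_2(a\vee b)$ for all $a,b$. Then $\int Fg_1\le\int Fg_2$ for every bounded measurable $F$ that is nondecreasing in each coordinate.

\item[(C)] \emph{The discrete Pr\'ekopa--Leindler inequality} (\cite{KL,HKS}). Let $g_1,g_2,g_3,g_4\colon\ZZ^K\to[0,\infty)$ satisfy $g_1(a)g_2(b)\le g_3(\lfloor\frac{a+b}2\rfloor)g_4(\lceil\frac{a+b}2\rceil)$ for all $a,b$. Then $\sum g_1\sum g_2\le\sum g_3\sum g_4$.

\item[(D)] \emph{Convergence of log-concave densities} (\cite[Proposition~2]{CS}). If log-concave densities on $\RR$ converge in distribution to a continuous density, then they converge to it uniformly.
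\end{enumerate}

We now compare the particles with the limit shape. Its density and counting function are
\[
 \rho(t):=\begin{cases}1,&t\le-2z,\\ \pi^{-1}\arccos(t/2z),&|t|\le2z,\\0,&t\ge2z,\end{cases}
 \qquad N(t):=\int_t^\infty\rho.
\]
The function $\sigma:=\rho-\one_{(-\infty,0)}$ is odd and supported on $[-2z,2z]$, and
\begin{equation}\label{eq:stieltjes}
 \int\frac{\sigma(t)\,dt}{w-t}=\log\frac{2w}{w+\sqrt{w^2-4z^2}}.
\end{equation}
Indeed, both sides are analytic off $[-2z,2z]$, vanish at infinity, and have imaginary part $-\pi\sigma$ on the upper side of the cut. Expanding at infinity gives $\int t\sigma(t)\,dt=z^2$. Put
\[
 V(x):=x\log\frac z{|x|}+x+\int\sigma(t)\log|x-t|\,dt.
\]
This function is odd and continuous. Differentiating it and using~\eqref{eq:stieltjes}, we find
\begin{equation}\label{eq:V}
 V(x)=0\quad(|x|\le2z),\qquad
 V(x)=-\int_{2z}^x\arcosh\frac t{2z}\,dt\quad(x\ge2z).
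\end{equation}

For a partition $\lambda$, a real number $t$, and $x,y\in\ZZ'$, define
\[
 D(t):=\#\{i:x_i>t\}-N(t),\qquad
 \eta(y):=\one_X(y)-\int_{y-1/2}^{y+1/2}\rho,\qquad
 U(x):=\sum_{t\in\ZZ}\frac{D(t)}{t-x}.
\]
Both $D$ and $\eta$ have bounded support. Moreover $\eta(y)=D(y-\frac12)-D(y+\frac12)$, so $\sum\eta=0$, and $|\eta|\le1$.

\begin{lemma}\label{lem:potential}
For every partition $\lambda$, all $x,y\in\ZZ'$ and all $t\in\ZZ$,
\begin{gather}
 v(x)=V(x)+U(x)+O(\log z),\label{eq:vVU}\\
 \pi^2D(t)=\sum_{x\in\ZZ'}\frac{U(x)}{t-x},\qquad
 \pi^2\eta(y)=\sum_{x\in\ZZ'\setminus\{y\}}\frac{U(x)-U(y)}{(x-y)^2-\frac14}.\label{eq:invert}
\end{gather}
\end{lemma}

\begin{proof}
For the empty partition, $P_0(w)=z^w/\Gamma(w+\frac12)$ and
\[
 v(x)=x\log z-\operatorname{sgn}(x)\log\Gamma(|x|+\tfrac12)=x\log\frac z{|x|}+x+O(1).
\]
In general $P_0$ is this function multiplied by $\prod_y(w-y)^{\one_X(y)-\one_{y<0}}$. Hence
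\[
 v(x)=x\log\frac z{|x|}+x+\sum_{y\ne x}\bigl(\one_X(y)-\one_{y<0}\bigr)\log|x-y|+O(1).
\]
In the integral defining $V(x)$, replace $\log|x-t|$ by $\log|x-y|$ on the unit cell centered at $y\ne x$, and omit the cell centered at $x$. Each of the $O(z)$ cells meeting $[-2z,2z]$ changes by $O(1/(1+|x-y|))$. Therefore
\[
 v(x)=V(x)+\sum_{y\ne x}\eta(y)\log|x-y|+O(\log z).
\]
For $d\in\ZZ$, let $h(d):=\sum_{j=1}^{|d|}(j-\frac12)^{-1}$. For $d\ne0$ this equals $\log|d|+c_0+O(d^{-2})$, with a constant $c_0$. Since $\sum\eta=0$ and $|\eta|\le1$, the sum above equals $\sum_y\eta(y)h(x-y)+O(1)$. Summation by parts, with $h(d+1)-h(d)=(d+\frac12)^{-1}$, gives $\sum_y\eta(y)h(x-y)=U(x)$. This proves~\eqref{eq:vVU}.

The first identity in~\eqref{eq:invert} follows from
\[
 \sum_{x\in\ZZ'}\frac1{(x-t)(x-t')}=\pi^2\one_{t=t'}\qquad(t,t'\in\ZZ).
\]
Its difference at $t=y\mp\frac12$ is $\pi^2\eta(y)=\sum_xU(x)/((x-y)^2-\frac14)$. The coefficients in this sum add up to zero, which gives the second identity.
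\end{proof}

The coefficients in the second identity of~\eqref{eq:invert} are positive. This is the maximum principle behind the next lemma.

\begin{lemma}\label{lem:rigid}
If $\ell\ge\log z$ and $\lambda$ is $\ell$-stable, then
\[
 \sup_{t\in\RR}|D(t)|\le C\ell\log z,\qquad x_1\le2z+C\ell z^{1/3}.
\]
The same bounds hold for $\lambda'$.
\end{lemma}

\begin{proof}
The number $\eta(\frac12)$ is not an integer, so $U$ is not identically zero by~\eqref{eq:invert}. We claim that $U$ takes both signs. With $S:=\sum_{t\in\ZZ}D(t)$, we have $U(x)=-S/x+O_{\lambda,z}(x^{-2})$ as $|x|\to\infty$. This proves the claim when $S\ne0$. When $S=0$, the function $U$ is summable, and its sum is zero because $\sum_{|x|<R}(t-x)^{-1}\to0$ as $R\to\infty$. The claim follows again.

Thus $U$ has a positive maximum at some $b$ and a negative minimum at some $a$. By~\eqref{eq:invert}, $\eta(b)<0<\eta(a)$. So $b$ is a hole with $b<2z+\frac12$, and $a$ is a particle with $a>-2z-\frac12$. By~\eqref{eq:V} and oddness, $V(b)\ge-1$ and $V(a)\le1$. Both points lie in the support of $\eta$, so $|a|,|b|\le z^3$. Now~\eqref{eq:vVU}, \eqref{eq:move} and stability give
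\[
 \max|U|\le U(b)-U(a)\le v(b)-v(a)+C\log z\le C\ell.
\]

The function $D$ vanishes for $|t|>z^3+1$ and is $O(z^3)$. Hence $|U(x)|\le Cz^6/|x|$ for $|x|>z^{10}$. Splitting the first sum in~\eqref{eq:invert} at $|x|=z^{10}$ gives $|D(t)|\le C\ell\log z$ for integers $t$. Between consecutive integers, $D$ changes by at most $2$.

Finally apply stability to the move $x_1\to b$. Since $U(b)\ge U(x_1)$, we obtain $-V(x_1)\le C\ell$. The function $-V$ is convex on $[2z,\infty)$, vanishes at $2z$, and is at least $c$ at $2z+z^{1/3}$. This gives the bound on $x_1$. The last assertion holds because $\lambda'$ is also $\ell$-stable.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Let $n$ be large. From now on,
\begin{equation}\label{eq:params}
 \begin{gathered}
 z:=\sqrt n-(\log n)^3,\qquad\Delta:=(\log z)^{10},\qquad K:=\bigl\lceil e^{(\log\log z)^2}\bigr\rceil,\\
 J:=K^4,\qquad B:=K^{30},\qquad T:=K^{2/3},\qquad\delta:=K^{-1/6}.
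 \end{gathered}
\end{equation}
For every $\varepsilon>0$ we have $\Delta\le K^\varepsilon$ and $K\le z^\varepsilon$ once $n$ is large. We use these two facts without further comment. The \emph{edge coordinates} of a partition are
\[
 s_i:=z^{-1/3}(x_i-2z).
\]
They lie in the lattice $\LL:=z^{-1/3}(\ZZ'-2z)$. Those of the conjugate partition are denoted by $s_i'$. The argument has four steps.
\begingroup
\setlength{\leftmargini}{4em}
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item[Step 1.] Under $\PP_n$, the counting function of the particles is within $\Delta$ of $N$.
\item[Step 2.] A gas of $K$ particles in a suitable external field has the limit~\eqref{eq:rrv}.
\item[Step 3.] The rows below row $K$ create such a field for the first $K$ rows.
\item[Step 4.] The constraint $|\lambda|=n$ has a negligible effect on the first $K$ rows.
\end{enumerate}
\endgroup

\subsection{Step 1: rigidity at fixed size}

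\begin{lemma}\label{lem:lower}
We have $\QQ_z\{|\lambda|=n\}\ge\exp(-C\log^7z)$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of $\ell$-stable partitions for $\ell=(1+8/\beta)\log z$. There are $O(z^6)$ moves, and each is injective. So~\eqref{eq:sizetail} and~\eqref{eq:inject} give $\QQ_z(\mathcal S)\ge\frac12$.

Let $\lambda\in\mathcal S$. By Lemma~\ref{lem:rigid}, $D$ is $O(\log^2z)$ and vanishes outside $[-3z,3z]$. We have
\[
 |\lambda|=\sum_{t\in\ZZ}\bigl(\#\{i:x_i>t\}-\max(-t,0)\bigr)
 =\sum_{t\in\ZZ}D(t)+\sum_{t\in\ZZ}\int_t^\infty\sigma .
\]
The last sum is $\int t\sigma(t)\,dt+O(z)=z^2+O(z)$. Hence $|\lambda|=z^2+O(z\log^2z)$. By the choice of $z$,
\[
 z\le n-|\lambda|\le Cz\log^3z .
\]
Write $n-|\lambda|$ as a sum of $O(\log^3z)$ integers $d\in[z/3,z]$.

For each summand $d$ in turn, we perform a move $a\to a+d$ with both points in $(-m,m)$, where $m:=\lfloor2z\rfloor$. A move changes $D$ by at most one. So throughout this process $D$ is $O(\log^3z)$ and vanishes outside $[-3z,3z]$. The required move always exists, because
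\[
 \sum_{-m<a<m-d}\bigl(\one_X(a)-\one_X(a+d)\bigr)
 =\int_{-m}^{-m+d}\rho-\int_{m-d}^m\rho+O(\log^3z)>0 .
\]
At each stage $\max|U|=O(\log^4z)$, and $V(a)=V(a+d)=0$. By~\eqref{eq:move} and~\eqref{eq:vVU}, each move changes $\log W$ by $O(\log^4z)$.

We have mapped $\mathcal S$ into the partitions of $n$, losing a factor of at most $\exp(C\log^7z)$ in weight. A preimage is determined by its image and the list of moves, so each image has at most $\exp(C\log^4z)$ preimages. The lemma follows.
\end{proof}

A \emph{column shift} adds an integer $q$ to each of the first $I$ column lengths, provided that the result is a partition. Here $1\le I\le n$ and $|q|\le n$. Let $\GG$ be the set of $\lambda\vdash n$ such that no move and no column shift multiplies $W(\lambda)$ by more than $\exp(\log^8z)$.

\begin{lemma}\label{lem:good}
We have $\PP_n(\GG)\ge1-z^{-10}$. If $\lambda\in\GG$, then both $\lambda$ and $\lambda'$ satisfy
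\begin{equation}\label{eq:good}
 \sup_{t\in\RR}|D(t)|\le\Delta,\qquad s_1\le\Delta .
\end{equation}
\end{lemma}

\begin{proof}
There are $O(z^6)$ moves and column shifts, and all are injective. By~\eqref{eq:inject} and Lemma~\ref{lem:lower},
\[
 1-\PP_n(\GG)\le Cz^6\exp(-\beta\log^8z+C\log^7z)\le z^{-10}.
\]
The bounds~\eqref{eq:good} follow from Lemma~\ref{lem:rigid} with $\ell=\log^8z$.
\end{proof}

\subsection{Step 2: particles in a regular field}

Put $A_j:=(3\pi j/2)^{2/3}$. A function $p\colon\RR\to[0,\infty)$ is called \emph{regular} if
\[
 p(s)=\one_{(s_{K+1},T]}(s)\,e^{\phi(s)}\prod_{j=K+1}^J(s-s_j),
\]
where the numbers $s_{K+1}>\cdots>s_J$ and the $C^1$ function $\phi$ satisfy
\begin{equation}\label{eq:regular}
 |s_j+A_j|\le\delta\quad(K<j\le J),\qquad
 \Bigl|\phi'(s)+\frac2\pi\sqrt{A_J}\Bigr|\le K^{-3/5}\quad(s_{K+1}\le s\le T).
\end{equation}
For $\bs=(s_1,\ldots,s_K)\in\RR^K$, set
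\begin{equation}\label{eq:mp}
 m_p(\bs):=\prod_{i<j\le K}(s_i-s_j)_+^\beta\prod_{i\le K}p(s_i)^\beta .
\end{equation}
Let $\nu_p$ be the probability measure on $\RR^K$ with density proportional to $m_p$. Let $\nu_p^\LL$ be the probability measure on $\LL^K$ with masses proportional to $m_p$. A \emph{test function} is a fixed Lipschitz function $F\colon\RR^r\to[0,1]$ that is nondecreasing in each coordinate. We apply it to the first $r$ coordinates of $\bs$.

The following lemma will verify~\eqref{eq:regular} both for the Gaussian ensemble and for partitions.

\begin{lemma}\label{lem:field}
Let $\varrho\ge0$ satisfy $\varrho(u)\le C\sqrt u$ for $u>0$, and $\varrho(u)=\pi^{-1}\sqrt u\,(1+O(uK^{-8}))$ for $0<u\le K^3$. Let $R>J$ be an integer with $R\le\int_0^\infty\varrho$, and for $0<j\le R$ let $u_j$ be the least solution of $\int_0^{u_j}\varrho=j$. Suppose that
\[
 |s_j+u_j|\le\delta/2\quad(K<j\le J),\qquad|s_j+u_j|\le T\quad(J<j\le R).
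\]
Then $|s_j+A_j|\le\delta$ for $K<j\le J$. Moreover, uniformly in $R$ and in $s\in[s_{K+1},T]$,
\[
 \sum_{J<j\le R}\frac1{s-s_j}=\int_0^{u_R}\frac{\varrho(u)}u\,du-\frac2\pi\sqrt{A_J}+O(K^{-2/3}).
\]
\end{lemma}

\begin{proof}
For $j\le J$ we have $u_j=A_j(1+O(A_jK^{-8}))=A_j+O(K^{-8/3})$, which gives the first assertion. In the same way,
\[
 \int_0^{u_J}\frac{\varrho(u)}u\,du=\frac2\pi\sqrt{A_J}+O(K^{-4}).
\]
For $j>J$ we have $u_j\ge cj^{2/3}$ and $s-s_j=u_j+O(T)$. Hence
\[
 \sum_{J<j\le R}\Bigl|\frac1{s-s_j}-\frac1{u_j}\Bigr|\le CT\sum_{j>J}j^{-4/3}=O(K^{-2/3}).
\]
Since $1/u_j$ decreases in $j$, the sum $\sum_{J<j\le R}1/u_j$ differs from $\int_J^Rdj/u_j=\int_{u_J}^{u_R}\varrho(u)\,du/u$ by at most $1/u_J=O(K^{-8/3})$.
\end{proof}

\begin{lemma}\label{lem:universal}
For every test function $F$, we have $\nu_p(F)=\EE F(\xi_1,\ldots,\xi_r)+o(1)$, uniformly over regular $p$.
\end{lemma}

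\begin{proof}
We first compare two regular functions $p$ and $\tilde p$. Put $\hat p(s):=\tilde p(s-3\delta)$. By~\eqref{eq:regular}, $\tilde s_j+3\delta\ge s_j+\delta$ for $K<j\le J$. In particular, both endpoints of the support of $\hat p$ exceed the corresponding endpoints for $p$. On the intersection of the two supports,
\[
 \Bigl(\log\frac{\hat p}p\Bigr)'(s)\ge\sum_{j=K+1}^J\frac\delta{(s-s_j)^2}-2K^{-3/5}
 \ge c\delta K^{-1/3}-2K^{-3/5}>0 .
\]
Here we kept only the terms with $j\le2K$, for which $s-s_j\le CK^{2/3}$. It follows that
\[
 p(a)\hat p(b)\le p(a\wedge b)\hat p(a\vee b)\qquad(a,b\in\RR).
\]
We also have
\[
 (a-b)_+(a'-b')_+\le(a\wedge a'-b\wedge b')_+\,(a\vee a'-b\vee b')_+ .
\]
To see this, we may assume $a\ge a'>b'\ge b$; the difference of the two sides is then $(a-a')(b'-b)$. Multiplying these inequalities shows that $m_p$ and $m_{\hat p}$, after normalization, satisfy the hypothesis of~(B). Thus $\nu_p(F)\le\nu_{\tilde p}(F)+C\delta$. By symmetry,
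\begin{equation}\label{eq:compare}
 |\nu_p(F)-\nu_{\tilde p}(F)|\le C\delta .
\end{equation}

Now take the Gaussian ensemble with $M:=K^{12}$, in the variables of~(A). Given $(s_j)_{j>K}$ and the event $s_1\le T$, the law of $(s_1,\ldots,s_K)$ is $\nu_{\tilde p}$, where
\[
 \tilde p(s)=\one_{(s_{K+1},T]}(s)\,\exp\bigl(-M^{1/3}s-\tfrac14M^{-1/3}s^2\bigr)\prod_{j=K+1}^M(s-s_j).
\]
Use~(A) with $\varepsilon=1/120$, so that $M^\varepsilon=K^{1/10}$. With probability $1-o(1)$, we have $s_1\le T$ and the hypotheses of Lemma~\ref{lem:field} hold with $\varrho=\varrho_M$ and $R=M$. Since $\int_0^\infty\varrho_M(u)\,du/u=M^{1/3}$, that lemma gives
\[
 \phi'(s)=\sum_{J<j\le M}\frac1{s-s_j}-M^{1/3}-\frac s{2M^{1/3}}=-\frac2\pi\sqrt{A_J}+O(K^{-2/3}).
\]
So the event $\mathcal E$ that $s_1\le T$ and $\tilde p$ is regular has probability $1-o(1)$. By conditioning and~\eqref{eq:compare}, for every regular $p$,
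\[
 \EE F(s_1,\ldots,s_r)=\EE[\nu_{\tilde p}(F);\mathcal E]+o(1)=\nu_p(F)+o(1).
\]
The left side converges to $\EE F(\xi_1,\ldots,\xi_r)$ by~\eqref{eq:rrv}.
\end{proof}

\begin{lemma}\label{lem:lattice}
For every test function $F$, we have $\nu_p^\LL(F)=\nu_p(F)+o(1)$, uniformly over regular $p$.
\end{lemma}

\begin{proof}
Let $\omega:=z^{-1/3}$ be the mesh of $\LL$, and put $\varepsilon:=z^{-1/6}$. Let $s_1^*>\cdots>s_K^*$ divide $[s_{K+1},T]$ into $K+1$ equal parts, and define $\Theta(\bs):=(1-\varepsilon)\bs+\varepsilon\bs^*$. The parts have length at least $cK^{-1/3}$, which exceeds $2\omega/\varepsilon$.

Suppose that $m_p(\bs)>0$ and $\|\hat\bs-\Theta(\bs)\|_\infty\le\omega$. Set $\hat s_j:=s_j$ for $K<j\le J$. Then $\hat s_1\le T$, and
\[
 \hat s_i-\hat s_j\ge(1-\varepsilon)(s_i-s_j)\qquad(i\le K,\ i<j\le J).
\]
Also $\|\hat\bs-\bs\|_\infty\le C\varepsilon T$ and $|\phi'|\le CK^{4/3}$. Therefore
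\begin{equation}\label{eq:contract}
 m_p(\hat\bs)\ge(1-\varepsilon)^{\beta KJ}e^{-C\varepsilon K^3}m_p(\bs)=(1-o(1))\,m_p(\bs).
\end{equation}

The cubes $\Theta(\bs)+[0,(1-\varepsilon)\omega)^K$ with $\bs\in\LL^K$ are disjoint, and each has volume $(1-o(1))\omega^K$. Integrating~\eqref{eq:contract} over them gives, for $G=F$ and for $G=1-F$,
\[
 \omega^K\sum_{\LL^K}m_pG\le(1+o(1))\int m_p\,(G+C\varepsilon T).
\]
Conversely, send a real vector $\bs$ to the lattice point obtained by rounding $\Theta(\bs)$ down. Each fiber has volume $(1+o(1))\omega^K$, so~\eqref{eq:contract} gives $\int m_p\le(1+o(1))\,\omega^K\sum_{\LL^K}m_p$. Dividing, we obtain $\nu_p^\LL(G)\le\nu_p(G)+o(1)$ for both choices of $G$.
\end{proof}

\subsection{Step 3: the field created by the lower rows}

Write a partition as $\lambda=(\bx,\mu)$, where $\bx:=(x_1,\ldots,x_K)$ and $\mu:=(\lambda_{K+1},\lambda_{K+2},\ldots)$. Given $\mu$, let $\nu_\mu$ be the probability measure proportional to $W(\bx,\mu)^\beta$ on the set of $\bx\in(\ZZ')^K$ with
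\begin{equation}\label{eq:support}
 x_{K+1}<x_K<\cdots<x_1\le2z+z^{1/3}T .
\end{equation}
If this set is empty, put $\nu_\mu:=0$. No condition on the size is imposed here. By~\eqref{eq:factor}, in edge coordinates $\nu_\mu$ is the measure $\nu^\LL_{p_\mu}$ with
\[
 p_\mu(s):=\one_{(s_{K+1},T]}(s)\,P_K(2z+z^{1/3}s).
\]

In edge coordinates the limit density is $\varrho(u):=z^{1/3}\rho(2z-z^{1/3}u)$. It is nondecreasing, and
\begin{equation}\label{eq:varrho}
 \varrho(u)\le C\sqrt u\quad(u>0),\qquad
 \varrho(u)=\frac{\sqrt u}\pi\bigl(1+O(uz^{-2/3})\bigr)\quad(0<u\le z^{2/3}).
\end{equation}

\begin{lemma}\label{lem:partitionfield}
If $\lambda=(\bx,\mu)\in\GG$, then $\bx$ satisfies~\eqref{eq:support} and $p_\mu$ is regular.
\end{lemma}

\begin{proof}
The first assertion follows from $s_1\le\Delta\le T$. Let $u_j$ be defined from $\varrho$ as in Lemma~\ref{lem:field}. By~\eqref{eq:good}, $|N(x_j)-j|\le\Delta+1$. For $j>K$, both $-s_j$ and $u_j$ therefore exceed $u_{K/2}$, beyond which $\varrho\ge cK^{1/3}$. Hence
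\[
 |s_j+u_j|\le C\Delta K^{-1/3}\le\delta/2\qquad(j>K),
\]
and Lemma~\ref{lem:field} applies for every $R>J$.

Up to an additive constant, the function $\phi$ belonging to $p_\mu$ is $\log P_J(2z+z^{1/3}s)$. For $R\ge2z$ we have $N(-R)=R$. So~\eqref{eq:stieltjes} at $w=2z$ gives
\[
 \int_0^{u_R}\frac{\varrho(u)}u\,du=z^{1/3}\int_{-R}^{2z}\frac{\rho(t)\,dt}{2z-t}=z^{1/3}\log\frac{2z+R}z .
\]
Combining this with~\eqref{eq:Pder} and Lemma~\ref{lem:field}, and letting $R\to\infty$, we obtain $\phi'(s)=-\frac2\pi\sqrt{A_J}+O(K^{-2/3})$ on $[s_{K+1},T]$.
\end{proof}

\subsection{Step 4: removing the size constraint}

Under $\PP_n$, the sum of the first $K$ rows is determined by $\mu$. To free it, we show that the first columns can absorb a prescribed number of cells at almost no cost.

Put $\kappa:=B^{-2/5}$ and $\mathcal U:=[-2B^{2/3},-B^{2/3}]$. Call $u\in\mathcal U$ \emph{admissible} for $\lambda$ if $|s_i'-u|\ge\kappa$ for all $i$. Let $\lambda\in\GG$. By~\eqref{eq:good} and~\eqref{eq:varrho}, only $O(B)$ of the $s'_i$ exceed $-3B^{2/3}$. So the proportion of points of $\mathcal U$ that are not admissible is
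\begin{equation}\label{eq:admissible}
 O(B\kappa B^{-2/3})=O(B^{-1/15}).
\end{equation}

Let $u$ be admissible, and let $t$ be an integer with $|t|\le z^{1/3}K^2$. Put $I:=\#\{i:s_i'>u\}$, so that $cB\le I\le CB$. Write $t=qI+m$ with $0\le m<I$. Define $\Psi_{u,t}\lambda$ by adding $q+1$ to each of the first $m$ column lengths and $q$ to each of the next $I-m$.

\begin{lemma}\label{lem:reservoir}
Fix $u\in\mathcal U$ and an integer $t$ with $|t|\le z^{1/3}K^2$. On the set of $\lambda=(\bx,\mu)\in\GG$ for which $u$ is admissible, $\Psi_{u,t}$ is an injection into the partitions of $n+t$. We have $\Psi_{u,t}\lambda=(\bx,\tilde\mu)$, where $\nu_{\tilde\mu}$ and $\nu_\mu$ have the same support. Uniformly in $\lambda$, $u$, $t$ and $\by$,
\[
 W(\bx,\tilde\mu)\ge(1-o(1))\,W(\bx,\mu),\qquad\nu_{\tilde\mu}(\by)=(1+o(1))\,\nu_\mu(\by).
\]
\end{lemma}

\begin{proof}
In edge coordinates, each of the first $I$ columns moves by at most $z^{-1/3}(|q|+1)\le CK^2/B$, which is less than $\kappa$. Hence the image is a partition, and it has exactly $I$ column coordinates above $u$. From the image we can thus recover $I$, then $q$ and $m$, and then $\lambda$.

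To estimate the weight, apply~\eqref{eq:factor} to $\lambda'$, and let $\chi(s):=\log P_I(2z+z^{1/3}s)$, with $P_I$ formed from $\lambda'$. By~\eqref{eq:good} and~\eqref{eq:varrho}, the number of $j>I$ with $u-s_j'\le d$ is at most $Cd(B^{1/3}+\sqrt d)+C\Delta$. For $d<\kappa$ it is zero. So~\eqref{eq:Pder} gives, for $s\ge u$,
\begin{equation}\label{eq:curv}
 0\le-\chi''(s)\le\sum_{j>I}\frac1{(u-s_j')^2}
 \le C\int_\kappa^\infty\frac{d(B^{1/3}+\sqrt d)+\Delta}{d^3}\,\mathrm dd\le C\Delta B^{4/5}.
\end{equation}
For $|\tau|\le\kappa$, put
\[
 g(\tau):=\sum_{i\le I}\bigl(\chi(s_i'+\tau)-\chi(s_i')\bigr).
\]
Then $g(0)=0$ and $0\le-g''\le C\Delta B^{9/5}$. When $z^{1/3}\tau$ is an integer, $g(\tau)$ is the change of $\log W$ under a column shift. Since $\lambda\in\GG$, this change is at most $\log^8z\le\Delta$. Choose such a value $\tau_0\in[\frac12B^{-9/10},B^{-9/10}]$. Taylor's formula gives
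\[
 \Delta\ge g(\pm\tau_0)\ge\pm\tau_0g'(0)-C\Delta ,
\]
so $|g'(0)|\le C\Delta B^{9/10}$. At $\tau=z^{-1/3}q$ we have $|\tau|\le CK^2/B$, and therefore
\[
 g(\tau)\ge-C\Delta\bigl(K^2B^{-1/10}+K^4B^{-1/5}\bigr)\ge-C\Delta/K=-o(1).
\]

It remains to add one more cell to each of the first $m$ columns. This does not decrease the Vandermonde factor in~\eqref{eq:factor}. The points $s'_1,\ldots,s_I'$ lie in $[u,\Delta]$, and the average of $\chi'$ over them is $g'(0)/I$. Together with~\eqref{eq:curv}, this shows that $|\chi'|\le B^2$ on $[u,\Delta+1]$. So the additional cells lower $\log W$ by at most $mB^2z^{-1/3}=o(1)$. This proves the bound on $W$.

Finally, the number of cells added or removed is at most $I(|q|+1)\le2z^{1/3}K^2$. They lie in the first $I$ columns, and in rows of index at least $\lambda_I'-|q|\ge z$. In particular, the first $K+1$ rows do not change, and neither does the set~\eqref{eq:support}. Every particle $x_j$ that changes is negative before and after the change, and the total displacement is at most $2z^{1/3}K^2$. Hence $\log P_K(w)$ changes by $O(K^2z^{-2/3})$ for $w\ge z$. All coordinates in~\eqref{eq:support} exceed $z$, so~\eqref{eq:factor} gives $\nu_{\tilde\mu}=\exp(O(K^3z^{-2/3}))\,\nu_\mu$.
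\end{proof}

We can now compare the law of $\bx$ at fixed size with the Poissonized measures $\nu_\mu$. The main error is relative, so the comparison applies to a single mass. Write $\EE_n$ for expectation under $\PP_n$.

\begin{lemma}\label{lem:exchange}
Uniformly over all functions $F\colon(\ZZ')^K\to[0,1]$,
\[
 \EE_nF(\bx)=(1+o(1))\,\EE_n[\nu_\mu(F);\GG]+O(z^{-10}).
\]
\end{lemma}

\begin{proof}
Give a triple $(\bx,\mu,\by)$ the mass $\Pi(\bx,\mu,\by):=\PP_n(\bx,\mu)\,\nu_\mu(\by)$. Fix $u\in\mathcal U$. Let $\Omega_u$ be the set of triples such that $(\bx,\mu)\in\GG$, the point $u$ is admissible for $(\bx,\mu)$, and $\nu_\mu(\by)>0$. For such a triple, put $t:=\sum_{i\le K}(x_i-y_i)$. Both $\bx$ and $\by$ satisfy~\eqref{eq:support}, so $|t|\le Cz^{1/3}KT\le z^{1/3}K^2$. Write $\Psi_{u,t}(\bx,\mu)=(\bx,\tilde\mu)$, and consider the map
\[
 (\bx,\mu,\by)\longmapsto(\by,\tilde\mu,\bx).
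\]
By the choice of $t$, the partition $(\by,\tilde\mu)$ has size $n$. The image determines $t$, so the map is injective on $\Omega_u$ by Lemma~\ref{lem:reservoir}. The definition of $\nu_{\tilde\mu}$ and the same lemma give
\[
 W(\by,\tilde\mu)^\beta\nu_{\tilde\mu}(\bx)=W(\bx,\tilde\mu)^\beta\nu_{\tilde\mu}(\by)
 \ge(1-o(1))\,W(\bx,\mu)^\beta\nu_\mu(\by).
\]
Thus $\Pi(\by,\tilde\mu,\bx)\ge(1-o(1))\,\Pi(\bx,\mu,\by)$. Since the map exchanges the two outer entries, summation yields
\[
 \sum_{\Omega_u}\Pi\,F(\by)\le(1+o(1))\,\EE_nF(\bx),\qquad
 \sum_{\Omega_u}\Pi\,F(\bx)\le(1+o(1))\,\EE_n\nu_\mu(F).
\]
Average over $u\in\mathcal U$. By~\eqref{eq:admissible}, the two left sides become $(1-o(1))\,\EE_n[\nu_\mu(F);\GG]$ and $(1-o(1))\,\EE_n[F(\bx);\GG]$. The lemma now follows from $\PP_n(\GG)\ge1-z^{-10}$.
\end{proof}

It remains to combine the four steps.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
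Let $F$ be a test function. By Lemmas~\ref{lem:universal}, \ref{lem:lattice} and~\ref{lem:partitionfield},
\begin{equation}\label{eq:conditional}
 \nu^\LL_{p_\mu}(F)=\EE F(\xi_1,\ldots,\xi_r)+o(1),\qquad\text{uniformly over }(\bx,\mu)\in\GG .
\end{equation}
Lemmas~\ref{lem:good} and~\ref{lem:exchange} then give $\EE_nF(s_1,\ldots,s_r)\to\EE F(\xi_1,\ldots,\xi_r)$. Test functions approximate the indicator of any upper orthant from above and from below. Hence $(s_1,\ldots,s_r)$ converges in distribution to $(\xi_1,\ldots,\xi_r)$. Finally, by~\eqref{eq:params},
\begin{equation}\label{eq:rescale}
 \frac{\lambda_i-2\sqrt n}{n^{1/6}}=(1+o(1))\,s_i+o(1)\qquad(i\le r).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $(\bx,\mu)\in\GG$. We first show that $x_1$ has a log-concave law under $\nu_\mu$. Translate $\ZZ'$ to $\ZZ$, and let $a,b\in\ZZ^K$. Put $a^*:=\lfloor\frac{a+b}2\rfloor$ and $b^*:=\lceil\frac{a+b}2\rceil$.

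The integers $a_i^*,b_i^*$ have the same sum as $a_i,b_i$ and differ by at most one. The same is true of $a_i^*-a_j^*,\ b_i^*-b_j^*$ in relation to $a_i-a_j,\ b_i-b_j$. The function $p_\mu$ is log-concave by~\eqref{eq:Pder}, and so is $d\mapsto d_+$. Applying these facts to each factor of~\eqref{eq:mp} gives
\[
 \nu_\mu(a)\,\nu_\mu(b)\le\nu_\mu(a^*)\,\nu_\mu(b^*).
\]
Now use~(C), taking $g_1,g_2$ to be the restrictions of $\nu_\mu$ to $\{x_1=x-1\}$ and $\{x_1=x+1\}$, and $g_3=g_4$ its restriction to $\{x_1=x\}$. This proves that the masses $\nu_\mu\{x_1=x\}$ are log-concave. Their support is an interval.

Choose any sequence $(\bx,\mu)\in\GG$ as $n\to\infty$. By~\eqref{eq:conditional}, the law of $s_1$ under $\nu_\mu$ converges to that of $\xi_1$. The limit has no atoms, so the largest mass tends to zero. Multiply the masses by $z^{1/3}$, and interpolate log-linearly between consecutive points of their support in $\LL$. The result is a log-concave function whose integral over each cell lies between the two adjacent masses. By unimodality, its indefinite integral differs from the distribution function of $s_1$ by at most a constant times the largest mass. After normalization by a factor $1+o(1)$, it is therefore a log-concave density converging in distribution to $f_\beta$. By~(D),
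\[
 \sup_{x\in\ZZ'}\bigl|z^{1/3}\nu_\mu\{x_1=x\}-f_\beta\bigl(z^{-1/3}(x-2z)\bigr)\bigr|\to0 .
\]
Since the sequence was arbitrary, the convergence is uniform over $\GG$.

Apply Lemma~\ref{lem:exchange} to the indicator of $\{x_1=x\}$. As $f_\beta$ is bounded, the last display holds with $\PP_n$ in place of $\nu_\mu$. The density $f_\beta$ is continuous and tends to zero at infinity, so the change of scale~\eqref{eq:rescale} completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:main} settles the Baik--Rains conjecture for all $\beta>0$, and Theorem~\ref{thm:local} identifies the individual probabilities for the first row. The parameter $\beta$ plays no role in Lemma~\ref{lem:rigid}. That lemma says that a diagram is rigid as soon as no single move greatly increases its weight. Through Lemma~\ref{lem:good}, it also shows that for every $\beta$ the whole boundary of a typical diagram lies within $O(\log^{10}n)$ of the limit shape.

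We have not tried to obtain a rate of convergence. Our choice of $K$ makes the errors decay more slowly than any power of $n$. It would be interesting to know the first correction to the centering $2\sqrt n$. We expect it to depend on the local arrangement of the particles in the bulk, which the present argument never examines.

Our results do not give log-concavity of $\PP_n\{\lambda_1=k\}$ in $k$. For $\beta=1$ this is a conjecture of B\'ona, Lackner and Sagan~\cite{BLS}. Near the typical length, the second difference of the logarithm should have order $n^{-1/3}$, whereas Lemma~\ref{lem:exchange} has a relative error that is only $o(1)$. Extending the theorem of~\cite{Xia} to general $\beta$ would require a version of that lemma for second differences.

\end{document}
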